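\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{mytheo}{Theorem}[section]
\newtheorem{mylem}{Lemma}[section]
\newtheorem{mycor}{Corollary}[section]
\newtheorem{mypro}{Proposition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\E}{\textsf{E}}
\newcommand{\Pp}{\textsf{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Mop}{M_{\mathrm{op}}}

\begin{document}

\title[Entropy bounds for chaoses and the R.I.P.]{Entropy Bounds for Suprema of Chaoses and a Nearly Optimal Restricted Isometry Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $p$-th moment bound for suprema of chaos processes generated by $\alpha$-subexponential variables, $0<\alpha\le2$, and in particular by log-concave-tailed variables. It uses the functional $\gamma_{2,2}$ and a relative entropy in place of Talagrand's $\gamma_2$ and $\gamma_\alpha$. For convex hulls of matrices it gives an explicit estimate whose order is attained. We deduce that an $m\times n$ partial random circulant matrix, with any set of rows, has the restricted isometry property of order $s$ once $m\gtrsim s\log^{2/\alpha}n\,(\log\log m)^2$. This is optimal up to the iterated logarithms. The earlier conditions were $m\gtrsim s\log^2s\log^2n$ for $\alpha=2$ and $m\gtrsim s^{2/\alpha}\log^{4/\alpha}n$ for $\alpha<2$. For time-frequency structured random matrices we obtain the condition $m\gtrsim s\log^{1+2/\alpha}m$.
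\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $\xi=(\xi_1,\dots,\xi_n)$ have independent centered real entries, and let $\A$ be a bounded family of $m\times n$ matrices. Each $A\in\A$ defines a nonhomogeneous chaos of order two, $\|A\xi\|_2^2-\E\|A\xi\|_2^2$. This paper is about the supremum
\[
Z_\A(\xi):=\sup_{A\in\A}\big|\|A\xi\|_2^2-\E\|A\xi\|_2^2\big|.
\]

Dai, Su, Ulyanov and Wang \cite{DSUW} gave $p$-th moment bounds for suprema of log-concave-tailed chaoses and applied them to the restricted isometry property (R.I.P.) of structured random matrices. Such a bound involves two tasks: to compare the $p$-th moment with the mean, and to estimate the mean. The first has now been settled. For Gaussian variables, the two-sided comparison conjectured in \cite{ALM} was proved by Bednorz, Martynek and Meller \cite{BMM}, and Zhao \cite{Zhao} proved it for decoupled chaoses with log-concave tails. These results leave the expected supremum unevaluated. In applications it is this term that determines the number of measurements, and it is the term we improve.

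We state the moment bound first, and then its consequences for the two classes of structured matrices treated in \cite{KMR,DSUW}.

\subsection{Suprema of Chaos Processes}
For $0<\alpha\le2$, a variable $\xi_1$ is called $\alpha$-subexponential when
\[
\|\xi_1\|_{\Psi_\alpha}:=\inf\{t>0:\E\exp(|\xi_1|^\alpha/t^\alpha)\le2\}<\infty.
\]
We write $\|A\|$ and $\|A\|_F$ for the spectral and Frobenius norms, and $\Mop(\A)$, $M_F(\A)$ for their suprema over $\A$. A sequence $(\mathcal P_j)_{j\ge0}$ of successively finer partitions of $\A$ is admissible if $|\mathcal P_0|=1$ and $|\mathcal P_j|\le2^{2^j}$. Let $P_j(A)$ be the cell of $\mathcal P_j$ containing $A$, and let $\Delta$ denote the diameter in the spectral norm. Following Talagrand \cite{Tal}, put
\begin{align*}
\gamma_2(\A)&=\inf\sup_{A\in\A}\sum_{j\ge0}2^{j/2}\Delta(P_j(A)),\\
\gamma_{2,2}(\A)&=\inf\sup_{A\in\A}\Big(\sum_{j\ge0}2^{j}\Delta(P_j(A))^2\Big)^{1/2},
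\end{align*}
with infima over admissible sequences. Clearly $\gamma_{2,2}\le\gamma_2$.

For subgaussian entries with $\|\xi_i\|_{\Psi_2}\le1$, Krahmer, Mendelson and Rauhut \cite{KMR} proved
\begin{equation}\label{eq:KMR}
\E Z_\A(\xi)\lesssim\Gamma\,\big(M_F(\A)+\Gamma\big),\qquad\Gamma=\gamma_2(\A)+\Mop(\A).
\end{equation}
The versions for $1\le\alpha\le2$ in \cite{DSUW} and for $0<\alpha\le1$ in \cite{DS} add a $\gamma_\alpha$-functional to $\Gamma$. For families indexed by $s$-sparse vectors, the known estimates of $\gamma_2$ lose a factor $\log s$, the number of scales in the chaining, and those of $\gamma_\alpha$ lose a power of $s$.

To avoid both losses we introduce another functional. Let
\[
\Sigma_N=\Big\{x\in[0,\infty)^N:\sum_ix_i\le1\Big\},\qquad\varphi(a,b)=a\log\frac ab-a+b\ge0,
\]
where $\varphi(0,b)=b$, and $\varphi(a,0)=\infty$ for $a>0$. The \emph{entropic radius} $\Lambda(\A)$ is the infimum of all $\lambda>0$ with the following property. There are finitely many matrices $B_1,\dots,B_N$ and a vector $\nu\in\Sigma_N$ with positive entries such that every $A\in\A$ has a representation
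\begin{equation}\label{eq:rep}
A=\sum_{i\le N}x_iB_i,\qquad x\in\Sigma_N,\qquad\sum_{i\le N}\|B_i\|^2\varphi(x_i,\nu_i)\le\lambda^2.
\end{equation}
Finally, set $\ell(m)=\log(e\log(em))$ and
\[
W(\A)=\gamma_{2,2}(\A)+\ell(m)\Lambda(\A)+\Mop(\A).
\]

\begin{mytheo}\label{thm:main}
Let $0<\alpha\le2$, and let $\xi$ have independent centered entries with $\|\xi_i\|_{\Psi_\alpha}\le L$. For every bounded family $\A$ of real $m\times n$ matrices and every $p\ge1$,
\begin{equation}\label{eq:main}
\|Z_\A(\xi)\|_{L_p}\lesssim_\alpha L^2\,W_p\,\big(M_F(\A)+W_p\big),
\end{equation}
where $W_p=\log^{1/\alpha-1/2}(en)\,W(\A)+p^{1/\alpha}\Mop(\A)$.
\end{mytheo}

For a convex hull, $W(\A)$ can be estimated without paying for the number of scales.

\begin{mycor}\label{cor:hull}
Let $\xi$ be as in Theorem \ref{thm:main}. Let $B_1,\dots,B_N$ be complex $m\times n$ matrices with $\|B_i\|\le1$, let $1\le s\le N$, and let
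\[
\A\subset\Big\{\sum_ix_iB_i:\ x\in\mathbb C^N,\ \|x\|_1\le1,\ \|x\|_2^2\le1/s\Big\}.
\]
Then \eqref{eq:main} holds with
\[
W_p=\log^{1/\alpha-1/2}(en)\sqrt{\log(em)\log(eN/s)}+p^{1/\alpha}.
\]
\end{mycor}

\textbf{Comments on these results.}

(i) A log-concave-tailed variable satisfies $\|\xi_i\|_{\Psi_1}\lesssim\|\xi_i\|_{L_2}$. Such variables are therefore covered without any regularity condition on their tails.

(ii) For every $\alpha$, the order of the bound in Corollary \ref{cor:hull} is attained (Proposition \ref{pro:lower}(i)). Theorem \ref{thm:main} does not dominate the earlier bounds for every family. For instance, the factor $\ell(m)$ is absent from \eqref{eq:KMR}. Section 4 shows that $W$ exceeds $\Gamma$ by at most this factor on finite families.

(iii) The work closest in method is that of Burstein, Iosevich and Krause \cite{BIK}. They charge all scales to a single relative entropy and obtain the R.I.P. of subsampled flat orthogonal transforms with the sharp number of rows. Their setting corresponds to diagonal $B_i$, and their argument records corrections row by row. General matrices have no common eigenvectors to play the role of these rows. Our estimate of $\gamma_{2,2}$ instead combines Maurey's empirical method and Fano's inequality with van Handel's interpolation and contraction scheme \cite{vH}. The use of convexity to save logarithms in chaining goes back to Talagrand's ellipsoid theorem \cite{Tal}; see \cite{GMPT} for quadratic empirical processes. The passage to non-Gaussian entries uses the decoupling inequality of \cite{DSUW} and, as in \cite{DS}, the moment comparison of \cite{LS}.

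\subsection{R.I.P. of Structured Random Matrices}
\subsubsection{Compressive Sensing}
A vector is $s$-sparse if it has at most $s$ nonzero entries. The restricted isometry constant of a matrix $\Phi$ is
\[
\delta_s=\sup\big\{\big|\|\Phi x\|_2^2-\|x\|_2^2\big|:\ x\text{ is $s$-sparse},\ \|x\|_2\le1\big\}.
\]
When these constants are small, sparse vectors can be recovered from $\Phi x$ by $l_1$-minimization \cite{CT}. In the next two theorems, $0<\alpha\le2$, $0<\delta<1$, and $\eta$ has independent real entries with mean $0$, variance $1$ and $\|\eta_i\|_{\Psi_\alpha}\le L$.

\subsubsection{Partial Random Circulant Matrices}
Fix any $\Omega\subset\mathbb Z_n$ with $|\Omega|=m$, and let
\[
\Phi=m^{-1/2}(\eta_{i-j})_{i\in\Omega,\,j\in\mathbb Z_n}.
\]
After a first bound of order $s^{3/2}$ in \cite{RRT}, the condition $m\gtrsim\delta^{-2}s\log^2s\log^2n$ was obtained for $\alpha=2$ in \cite{KMR}. For $1\le\alpha\le2$, the condition of \cite{DSUW} is
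\begin{equation}\label{eq:old}
m\gtrsim_{\alpha,L}\delta^{-2}\max\{s^{2/\alpha}\log^{4/\alpha}n,\ s\log^2s\log^2n\},
\end{equation}
and \cite{DS} extends this row count to $\alpha\le1$. Truncating the entries and applying \eqref{eq:KMR} gives a condition linear in $s$, at the price of further logarithms. For a \emph{random} set $\Omega$ more is known. The R.I.P. holds for bounded entries when $m\gtrsim_\delta s\log^2s\log n$ \cite{HPX}, and \cite{MRW} proves recovery guarantees that bypass the R.I.P.

\begin{mytheo}\label{thm:circ}
Let $1\le s\le n$, and suppose that one of the following two conditions holds:
\begin{align}
m&\ge C(\alpha,L)\,\delta^{-2}s\,\log^{2/\alpha}(en)\ \ell(m)\big(\ell(m)+\log(1/\delta)\big),\label{eq:c1}\\
m&\ge C(\alpha,L)\,\delta^{-2}s\,\log^{2/\alpha-1}(en)\log(em)\log(en/s).\label{eq:c2}
\end{align}
Then the restricted isometry constant of $\Phi$ satisfies
\begin{equation}\label{eq:prob}
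\Pp\{\delta_s\le\delta\}\ge1-\exp\big(-c(\alpha,L)(\delta^2m/s)^{\alpha/2}\big).
\end{equation}
\end{mytheo}

For fixed $\delta$ and Gaussian or Rademacher entries, \eqref{eq:c1} reads
\[
m\gtrsim s\log n\,(\log\log m)^2.
\]
By Proposition \ref{pro:lower}(ii), Weibull entries require $m\gtrsim_\alpha s\log^{2/\alpha}(n/s)$, whatever $\Omega$ is. Thus for fixed $\delta$ and $s\le n^{1-c}$, condition \eqref{eq:c1} is optimal up to the factor $\ell(m)^2$, for every $\alpha$. For Gaussian entries and $m=n$, condition \eqref{eq:c2} is optimal up to a constant by Proposition \ref{pro:lower}(iii). The largest admissible sparsity is then of order $n/(\log n\log\log n)$, so at least one factor $\ell(m)$ is needed in \eqref{eq:c1}.

\subsubsection{Time-Frequency Structured Random Matrices}
Let $G$ be an abelian group of order $m$. For $a\in G$ and a character $\chi$ of $G$, define $(\pi(a,\chi)h)(t)=\chi(t)h(t-a)$. Let $\Psi_h$ be the $m\times m^2$ matrix with columns $\pi(a,\chi)h$, acting on complex vectors. For $G=\mathbb Z_m$, the conditions of \cite{KMR,DSUW} are those quoted above with $n$ replaced by $m$.

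\begin{mytheo}\label{thm:gabor}
Let $h=\eta/\sqrt m$. The restricted isometry constant of $\Psi_h$ satisfies \eqref{eq:prob} whenever
\[
m\ge C(\alpha,L)\,\delta^{-2}s\log^{1+2/\alpha}(em).
\]
\end{mytheo}

For $\alpha=2$ this removes the factor $\log^2s$ from the result of \cite{KMR}. The remaining order $s\log^2m$ is optimal for $G=\mathbb Z_2^d$ (Proposition \ref{pro:lower}(iv)). Since $1+2/\alpha\le4/\alpha$, Theorems \ref{thm:circ} and \ref{thm:gabor} contain Theorems 1.2 and 1.3 of \cite{DSUW}, including their probability estimates.

\subsection{Organization of the paper}
Section 2 collects the tools. Section 3.1 proves Theorem \ref{thm:main}, Section 3.2 proves Corollary \ref{cor:hull}, and Sections 3.3 and 3.4 prove the two R.I.P. theorems. Section 4 compares $W$ with $\gamma_2$, treats bounded orthonormal systems and says what remains open. The lower bounds are in the Appendix.

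\section{Preliminaries}

\subsection{Notations}
We write $f\lesssim g$ if $f\le Cg$ with a universal constant, and subscripts list the parameters on which the constant may depend. A tilde marks an independent copy, $g$ is a standard Gaussian vector in $\mathbb R^n$, and $\varepsilon_l$ are independent random signs. Given real matrices $B_1,\dots,B_N$, we put
\begin{gather*}
B(x)=\sum_ix_iB_i,\qquad\Sigma_{N,s}=\{x\in\Sigma_N:\|x\|_2^2\le1/s\},\\
D(y,w)=\sum_i\|B_i\|^2\varphi(y_i,w_i),\qquad H(y|w)=\sum_i\varphi(y_i,w_i).
\end{gather*}
For probability vectors, $H$ is the usual relative entropy. For symmetrization, the contraction principle, Gaussian concentration and Sudakov's inequality we refer to \cite{LT}.

\subsection{Decoupling and Moments}
Let $\zeta_i=\kappa_ig_i$, where $\kappa_i=E_i^{1/\alpha-1/2}$ and the $E_i$ are independent standard exponential variables, independent of $g$. Then $\|\zeta_i\|_{L_p}\asymp_\alpha p^{1/\alpha}$ and $\|\zeta_i\|_{\Psi_\alpha}\lesssim_\alpha1$. For $\alpha=2$ we have $\zeta=g$, and in this case the next lemma with $\xi=g$ is due to Arcones and Gin\'e \cite{AG}.

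\begin{mylem}\label{lem:dec}
For $\xi$ as in Theorem \ref{thm:main}, a bounded family $\mathcal S$ of $n\times n$ matrices and $p\ge1$,
\[
\Big\|\sup_{S\in\mathcal S}|\xi^\top S\xi-\E\xi^\top S\xi|\Big\|_{L_p}\lesssim_\alpha L^2\Big\|\sup_{S\in\mathcal S}|\zeta^\top S\tilde\zeta|\Big\|_{L_p}.
\]
\end{mylem}
\begin{proof}
Take $L=1$. Proposition 3.1 of \cite{DSUW} states this inequality, with a constant depending only on $c\ge1$, for any $\xi,\zeta$ with independent centered entries such that $\Pp\{\xi_i^2\ge t\}\le c\Pp\{c|\zeta_i\tilde\zeta_i|\ge t\}$ for all $i$ and $t>0$. This condition holds with $c=c(\alpha)$, because $\Pp\{\xi_i^2\ge t\}\le2\exp(-t^{\alpha/2})$ and
\[
\Pp\{|\zeta_i\tilde\zeta_i|\ge t\}\ge\Pp\{|g_i|\ge t^{\alpha/4}\}^2\,\Pp\{E_i\ge t^{\alpha/2}\}^2\gtrsim\exp(-4t^{\alpha/2}).\qedhere
\]
\end{proof}

\begin{mylem}\label{lem:ws}
If $F$ is a seminorm on $\mathbb R^n$ with $F\le r\|\cdot\|_2$, then $\|F(\zeta)\|_{L_p}\lesssim_\alpha\E F(\zeta)+p^{1/\alpha}r$ for $p\ge1$.
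\end{mylem}
\begin{proof}
We may assume $p\ge2$. Write $F=\sup_{t\in T}|\langle t,\cdot\rangle|$, where $\|t\|_2\le r$ on $T$. By \cite[Theorem 1.1]{LS}, independent centered variables with $\|\zeta_i\|_{L_{2q}}\le\beta\|\zeta_i\|_{L_q}$ for all $q\ge2$ satisfy
\[
\|F(\zeta)\|_{L_p}\lesssim_\beta\E F(\zeta)+\sup_{t\in T}\|\langle t,\zeta\rangle\|_{L_p}.
\]
Conditioning on $\kappa$ gives $\|\langle t,\zeta\rangle\|_{L_p}\le\sqrt p\,\|\sum_it_i^2\kappa_i^2\|_{L_{p/2}}^{1/2}\lesssim_\alpha p^{1/\alpha}\|t\|_2$.
\end{proof}

\subsection{Sums of Random Matrices}
\begin{mylem}\label{lem:mat}
(i) If $C_1,\dots,C_k$ are fixed $m\times n$ matrices with $\|C_l\|\le1$, then $\E\|\sum_l\varepsilon_lC_l\|\lesssim\sqrt{k\log(em)}$.

(ii) Let $Z_l$ be independent centered $m\times m$ matrices with $\|Z_l\|\le r$. If $\sum_l\E Z_lZ_l^\top$ and $\sum_l\E Z_l^\top Z_l$ have norm at most $v$, then
\[
\E\Big\|\sum_lZ_l\Big\|\lesssim\sqrt{v\log(em)}+r\log(em).
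\]
\end{mylem}
\begin{proof}
For $q\ge1$, the noncommutative Khintchine inequality \cite{LP} bounds the expected Schatten $2q$-norm of $\sum_l\varepsilon_lC_l$ by $C\sqrt{qM}$, where $M$ is the larger of the Schatten $q$-norms of $\sum_lC_lC_l^\top$ and $\sum_lC_l^\top C_l$. Both matrices have norm at most $k$ and trace at most $km$, so $M\le km^{1/q}$. Taking $q=\log(em)$ gives (i). Part (ii) is the matrix Bernstein inequality \cite[Theorem 6.1.1]{Tropp}.
\end{proof}

\subsection{Relative Entropy}
The first lemma is a form of Csisz\'ar's Pythagorean inequality \cite{Cs}.

\begin{mylem}\label{lem:pyth}
Let $U(x)=\sum_ia_i\varphi(x_i,\nu_i)+q(x)$, where $a_i,\nu_i>0$ and $q$ is a nonnegative quadratic form. If $w$ minimizes $U$ on a compact convex set $K\subset\Sigma_N$, then for all $y\in K$
\[
\sum_ia_i\varphi(y_i,w_i)+q(y-w)\le U(y)-U(w).
\]
\end{mylem}
\begin{proof}
The right derivative of $t\mapsto U(w+t(y-w))$ at $0$ is nonnegative. It would be $-\infty$ if $w_i=0<y_i$ for some $i$, so this does not happen. The derivative therefore equals
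\[
\sum_{i:\,w_i>0}a_i(y_i-w_i)\log(w_i/\nu_i)+\langle\nabla q(w),y-w\rangle,
\]
which is the right side of the claim minus its left side.
\end{proof}

The second lemma combines Gaussian concentration with a variant of the weighted Pinsker inequality of Bolley and Villani \cite{BV}.

\begin{mylem}\label{lem:local}
Let $B_1,\dots,B_N$ be nonzero $m\times n$ matrices and $w\in K\subset\Sigma_N$. Suppose that $\|B(y-w)\|\le r$ for $y\in K$. For fixed $v\in\mathbb R^m$ and $t\ge0$, with probability at least $1-e^{-t^2/2}$,
\[
|\langle v,B(y-w)g\rangle|\le\|v\|_2\big(7\sqrt{D(y,w)}+tr\big)\quad\text{for all }y\in K.
\]
\end{mylem}
\begin{proof}
We first show that for $a,b,h\ge0$ and $\mu>0$,
\begin{equation}\label{eq:elem}
\mu h|a-b|\le\varphi(a,b)+\mu^2\big(a+3be^{h^2/4}\big).
\end{equation}
We use the inequality $az\le\varphi(a,b)+b(e^z-1)$, valid for all real $z$. If $\mu\le1$, take $z=\pm\mu h$ and note that $e^z-1-z\le\mu^2e^h\le3\mu^2e^{h^2/4}$. If $\mu>1$, take $z=h^2/4$ to get
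\[
\mu ha\le\mu^2a+ah^2/4\le\mu^2a+\varphi(a,b)+be^{h^2/4},
\]
and add $\mu hb\le\mu^2be^{h^2/4}$. This proves \eqref{eq:elem}.

Assume $\|v\|_2=1$, and put $\sigma_i=\|B_i\|$ and $h_i=|\langle v,B_ig\rangle|/\sigma_i$. Since $\E e^{h_i^2/4}\le\sqrt2$, the event $\sum_iw_ie^{h_i^2/4}\le3$ has probability at least $1/2$. On this event, apply \eqref{eq:elem} with $\mu=\theta/\sigma_i$, multiply by $\sigma_i^2$ and sum over $i$. For all $\theta>0$ and $y\in K$ this gives
\[
\theta\,|\langle v,B(y-w)g\rangle|\le D(y,w)+10\theta^2.
\]
Optimizing in $\theta$, we see that
\[
f(g)=\sup_{y\in K}\big\{|\langle v,B(y-w)g\rangle|-7\sqrt{D(y,w)}\big\}
\]
is at most $0$ with probability at least $1/2$. As $f$ is $r$-Lipschitz, Gaussian concentration gives $\Pp\{f(g)>tr\}\le e^{-t^2/2}$.
\end{proof}

\subsection{The Generic Chaining}
The functionals $\gamma_{2,2}$, $\Lambda$ and $W$ are positively homogeneous and increase with the family. Let $\mathcal Q_j$, $j\ge0$, be partitions of $\A$, not necessarily nested, with $|\mathcal Q_j|\le2^{2^{j+1}}$. Taking $\mathcal P_{j+2}$ to be the common refinement of $\mathcal Q_0,\dots,\mathcal Q_j$ shows that
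\begin{equation}\label{eq:nonnested}
\gamma_{2,2}(\A)^2\lesssim\Delta(\A)^2+\sup_{A\in\A}\sum_{j\ge0}2^j\Delta(Q_j(A))^2.
\end{equation}
If we fix a decomposition of each element of $\A+\A'$ and apply this to product partitions, we get
\begin{equation}\label{eq:subadd}
\gamma_{2,2}(\A+\A')\lesssim\gamma_{2,2}(\A)+\gamma_{2,2}(\A').
\end{equation}

We shall sum along a chain by bisection, as in the Rademacher--Menshov inequality. The splitting points are chosen so that only one of the two terms acquires a logarithm. For vectors $X_0,\dots,X_k$ and $Y_0,\dots,Y_k$, write $X_{ab}=X_b-X_a$, $Y_{ab}=Y_b-Y_a$ and
\[
V(a,c)^2=\max_{a=t_0<\dots<t_r=c}\ \sum_{i=1}^r\big(\|X_{t_{i-1}t_i}\|_2^2+\|Y_{t_{i-1}t_i}\|_2^2\big),
\]
where $r$ is arbitrary.

\begin{mylem}\label{lem:bisect}
Let $\psi_0\le\dots\le\psi_k$ and $T,\beta_0,\dots,\beta_{k-1}\ge0$. Suppose that
\begin{equation}\label{eq:hyp}
|\langle v,Y_{bc}\rangle|\le T\|v\|_2\big(\sqrt{\psi_c-\psi_b}+\beta_b\big)
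\end{equation}
whenever $b<c$ and $v$ is $X_{b,b+1}$ or one of the $X_{ab}$, $a<b$. Suppose the same with $X$ and $Y$ exchanged. Put $\beta(a,c)^2=\sum_{a\le b<c}\beta_b^2$. Then for all $a<c$,
\[
|\langle X_{ac},Y_{ac}\rangle|\lesssim T\,V(a,c)\big(\log(ek)\sqrt{\psi_c-\psi_a}+\beta(a,c)\big).
\]
\end{mylem}
\begin{proof}
Let $f(d)=1+11\log d$ and $h(d)=21-20/\sqrt d$. We prove by induction on $d=c-a$ that
\[
|\langle X_{ac},Y_{ac}\rangle|\le T\,V(a,c)\big(f(d)\sqrt{\psi_c-\psi_a}+h(d)\beta(a,c)\big).
\]
For $d=1$ this follows from \eqref{eq:hyp}. For $d\ge2$, at least $d/4$ integers lie in $[a+d/4,c-d/4]$, so one of them, $b$, has $\beta_b\le2\beta(a,c)/\sqrt d$. Expand
\[
\langle X_{ac},Y_{ac}\rangle=\langle X_{ab},Y_{ab}\rangle+\langle X_{bc},Y_{bc}\rangle+\langle X_{ab},Y_{bc}\rangle+\langle Y_{ab},X_{bc}\rangle.
\]
We have $V(a,b)^2+V(b,c)^2\le V(a,c)^2$. By the induction hypothesis and the Cauchy--Schwarz inequality, the first two terms contribute at most
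\[
T\,V(a,c)\big(f(3d/4)\sqrt{\psi_c-\psi_a}+h(3d/4)\beta(a,c)\big).
\]
By \eqref{eq:hyp}, the last two contribute at most $3T\,V(a,c)(\sqrt{\psi_c-\psi_a}+\beta(a,c)/\sqrt d)$. It remains to note that $f(3d/4)+3\le f(d)$ and $h(3d/4)+3/\sqrt d\le h(d)$.
\end{proof}

\section{Proofs for the Main Results}

\subsection{The Proof of Theorem \ref{thm:main}}
The main step concerns decoupled Gaussian chaos. We represent each cell of a partition by the minimizer of a convex potential on its convex hull. This makes the increments along every chain square summable.

\begin{mypro}\label{pro:gauss}
For every bounded family $\A$ of real $m\times n$ matrices,
\[
\E\sup_{A\in\A}|\langle Ag,A\tilde g\rangle|\lesssim W(\A)\big(M_F(\A)+W(\A)\big).
\]
\end{mypro}
\begin{proof}
By monotone convergence we may assume that $\A$ is finite, and also that $M_F=M_F(\A)>0$. Fix $\lambda>\Lambda(\A)$ and representations $A=B(x(A))$ as in \eqref{eq:rep}, discarding any zero $B_i$. Fix $\gamma>\gamma_{2,2}(\A)$ and an admissible sequence such that the numbers $\beta_j=2^{j/2}\Delta(P_j(A))$ satisfy $\sum_j\beta_j^2\le\gamma^2$ for every $A$. Put $W_0=\gamma+\ell(m)\lambda$ and $J=\lceil\log_2m\rceil$.

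\emph{Step 1: the chains.} Let
\[
U(x)=D(x,\nu)+\lambda^2M_F^{-2}\|B(x)\|_F^2.
\]
For each cell $P$, let $K_P$ be the convex hull of $\{x(A):A\in P\}$, and let $w_P$ minimize $U$ on $K_P$. Given $A\in\A$, put $w_j=w_{P_j(A)}$ for $0\le j\le J$ and $w_{J+1}=x(A)$. Suppressing the dependence on $A$, write
\[
A_j=B(w_j),\qquad\psi_j=U(w_j),\qquad X_j=A_jg,\qquad Y_j=A_j\tilde g.
\]
If $b<c$, then $w_c\in K_{P_b(A)}$, and Lemma \ref{lem:pyth} gives
\begin{equation}\label{eq:budget}
D(w_c,w_b)+\lambda^2M_F^{-2}\|A_c-A_b\|_F^2\le\psi_c-\psi_b.
\end{equation}
Moreover $0\le\psi_0\le\dots\le\psi_{J+1}\le2\lambda^2$.

\emph{Step 2: the union bound.} Condition on $g$ and let $t\ge4$. For $0\le b\le J$ and $P\in\mathcal P_b$, we apply Lemma \ref{lem:local} to $\tilde g$ with $K=K_P$, $w=w_P$, $r=\Delta(P)$ and $2^{b/2}t$ in place of $t$. This choice of $r$ is valid because taking convex hulls preserves diameters. We use the following pairs $(P,v)$.

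If $b<J$, we take $P=P_b(A)$ for $A\in\A$, and $v$ equal to $X_0$, $X_{b,b+1}$ or $X_{ab}$ with $a<b$. These vectors depend on $A$ only through $P_{b+1}(A)$, so there are at most $(b+2)2^{2^{b+1}}$ pairs.

If $b=J$, we take all $P\in\mathcal P_J$ and all $v$ in a $1/2$-net of the unit sphere of $\mathbb R^m$. This gives at most $2^{2^J}5^m$ pairs. A bound on the net extends to all $v\in\mathbb R^m$ at the cost of a factor $2$.

In both cases there are at most $\exp(3\cdot2^b)$ pairs. We argue in the same way with $g$ and $\tilde g$ exchanged. The total probability of failure is at most
\[
2\sum_{b\ge0}\exp\big((3-t^2/2)2^b\big)\le4e^{-t^2/4}.
\]
Let $T$ be the least number such that the hypotheses of Lemma \ref{lem:bisect}, with $k=J+1$, hold for all $A\in\A$, and hold also for the additional test vectors $X_0$ and $Y_0$. By \eqref{eq:budget}, we have shown that $\Pp\{T>4t\}\le4e^{-t^2/4}$ for $t\ge4$. Hence $\E T^2\lesssim1$.

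\emph{Step 3: closing the estimate.} Let $V$ be the maximum of $V(0,J+1)$ over $A\in\A$. Let $\mathcal S$ be the finite family of matrices
\[
S=\sum_{i=1}^r(A_{t_i}-A_{t_{i-1}})^\top(A_{t_i}-A_{t_{i-1}}),\qquad A\in\A,\quad0=t_0<\dots<t_r=J+1.
\]
Then $V^2=\max_{S\in\mathcal S}(g^\top Sg+\tilde g^\top S\tilde g)$, and $\operatorname{tr}S\le2M_F^2$ by \eqref{eq:budget}. Apply Lemma \ref{lem:bisect} on each interval $[t_{i-1},t_i]$ and sum by the Cauchy--Schwarz inequality. Since $\log(e(J+1))\lesssim\ell(m)$, we obtain
\begin{equation}\label{eq:S}
\max_{S\in\mathcal S}|g^\top S\tilde g|\lesssim TVW_0.
\end{equation}
The Gaussian case of Lemma \ref{lem:dec} now yields
\[
\E V^2\le4M_F^2+2\E\max_{S\in\mathcal S}|g^\top Sg-\operatorname{tr}S|\lesssim M_F^2+W_0\|V\|_{L_2}.
\]
As $\E V^2$ is finite, it follows that $\|V\|_{L_2}\lesssim M_F+W_0$.

Finally, write $Ag=X_0+X_{0,J+1}$ and $A\tilde g=Y_0+Y_{0,J+1}$. By \eqref{eq:S} and the tests with $X_0$ and $Y_0$,
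\[
\max_{A\in\A}|\langle Ag,A\tilde g\rangle|\lesssim|\langle X_0,Y_0\rangle|+TW_0\big(\|X_0\|_2+\|Y_0\|_2+V\big).
\]
The matrix $A_0$ does not depend on $A$ and lies in the convex hull of $\A$. Hence $\E|\langle X_0,Y_0\rangle|\le\|A_0^\top A_0\|_F\le\Mop(\A)M_F$ and $\E\|X_0\|_2^2\le M_F^2$. Take expectations, and let $\lambda\downarrow\Lambda(\A)$ and $\gamma\downarrow\gamma_{2,2}(\A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $W_*=\log^{1/\alpha-1/2}(en)W(\A)$ and
\[
Z=\sup_{A\in\A}|\langle A\zeta,A\tilde\zeta\rangle|,\qquad R=\sup_{A\in\A}\|A\zeta\|_2.
\]
By Lemma \ref{lem:dec}, it suffices to bound $\|Z\|_{L_p}$. The same lemma with $\xi=\zeta$ gives
\begin{equation}\label{eq:R}
\E R^2\lesssim_\alpha M_F(\A)^2+\E Z.
\end{equation}

Let $D_\kappa$ be the diagonal matrix with entries $\max\{\kappa_i,\tilde\kappa_i\}$. The definitions give $W(\A D_\kappa)\le\|D_\kappa\|W(\A)$. Condition on $\kappa,\tilde\kappa$, use the contraction principle in $g$ and in $\tilde g$, and apply Proposition \ref{pro:gauss}:
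\begin{align*}
\E_{g,\tilde g}Z&\le\E_{g,\tilde g}\sup_{A\in\A}|\langle AD_\kappa g,AD_\kappa\tilde g\rangle|\\
&\lesssim\|D_\kappa\|W(\A)\big(M_F(\A D_\kappa)+\|D_\kappa\|W(\A)\big).
\end{align*}
We have $\E\|D_\kappa\|^2\lesssim_\alpha\log^{2/\alpha-1}(en)$. Also $\|AD_\kappa\|_F^2\le\E_g\|A\zeta\|_2^2+\E_{\tilde g}\|A\tilde\zeta\|_2^2$, so $\E M_F(\A D_\kappa)^2\le2\E R^2$. With \eqref{eq:R}, this gives $\E Z\lesssim_\alpha W_*(M_F(\A)+\sqrt{\E Z}+W_*)$. Since $\E Z$ is finite,
\[
\E Z\lesssim_\alpha W_*(M_F(\A)+W_*),\qquad\E R\lesssim_\alpha M_F(\A)+W_*.
\]

To pass to $L_p$, we apply Lemma \ref{lem:ws} three times. As a seminorm of $\zeta$, the variable $Z$ has $r=\Mop(\A)\sup_A\|A\tilde\zeta\|_2$. As a seminorm of $\tilde\zeta$, the variable $\E_\zeta Z$ has $r=\Mop(\A)\E R$. The seminorm $R$ has $r=\Mop(\A)$. Therefore
\begin{align*}
\|Z\|_{L_p}&\lesssim_\alpha\|\E_\zeta Z\|_{L_p}+p^{1/\alpha}\Mop(\A)\|R\|_{L_p}\\
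&\lesssim_\alpha\E Z+p^{1/\alpha}\Mop(\A)\E R+p^{2/\alpha}\Mop(\A)^2,
\end{align*}
and \eqref{eq:main} follows.
\end{proof}

\subsection{The Proof of Corollary \ref{cor:hull}}
Let $B_1,\dots,B_N$ be real $m\times n$ matrices with $\|B_i\|\le1$, let $s\ge1$, and put $\Theta=\log(3+2N/s)$. We regard $y\in\Sigma_N$ as a probability vector by adding an index $*$, with $y_*=1-\sum_{i\le N}y_i$ and $B_*=0$. Let $\nu_*=1/2$ and $\nu_i=1/(2N)$ for $i\le N$. Jensen's inequality gives
\begin{equation}\label{eq:theta}
H(y|\nu)\le\log\big(2y_*^2+2N/s\big)\le\Theta,\qquad y\in\Sigma_{N,s},
\end{equation}
where $H$ includes the index $*$. Since $\varphi\ge0$, this implies
\begin{equation}\label{eq:Lambda}
\Lambda(B(\Sigma_{N,s}))^2\le\Theta.
\end{equation}

The next proposition converts a rate of statistical estimation into a bound on $\gamma_{2,2}$.

\begin{mypro}\label{pro:gamma}
Let $K\subset\Sigma_{N,s}$ be compact and convex, and let $\tau\ge2$. Suppose that for each $k\ge1$ there is a matrix-valued function $\widehat B_k$ of $k$ indices such that
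\[
\E\|\widehat B_k(I_1,\dots,I_k)-B(y)\|\le\tau/\sqrt k
\]
whenever $y\in K$ and $I_1,\dots,I_k$ are independent with law $y$. Then $\gamma_{2,2}(B(K))^2\lesssim\tau^2\Theta$.
\end{mypro}
\begin{proof}
It suffices to construct partitions of $K$ for the pseudometric $d(x,y)=\|B(x-y)\|$, in which $K$ has diameter at most $2\le\tau$. Put $t_j=c_02^j/\tau^2$, where $c_0=2^{-15}\log2$, and
\[
F_j(x)=\min_{y\in K}\big\{H(y|\nu)+t_jd(x,y)^2\big\},\qquad x\in K.
\]
Let $y_j(x)$ be a minimizer and $r_j(x)=d(x,y_j(x))$. By \eqref{eq:theta}, $0\le F_j\le\Theta$. Using $y_j(x)$ as a competitor for $F_{j-1}(x)$ gives $t_jr_j(x)^2/2\le F_j(x)-F_{j-1}(x)$. Hence
\begin{equation}\label{eq:r}
\sum_{j\ge1}2^jr_j(x)^2\lesssim\tau^2\Theta.
\end{equation}

Let $j\ge2$, and let $P\subset K$ have diameter $\Delta>0$. We claim that
\[
P'=\{x\in P:r_j(x)\le\Delta/8\}
\]
splits into fewer than $2^{2^j}$ sets of diameter at most $\Delta/2$. Assume $P'\ne\emptyset$, and let $w$ minimize $H(\cdot|\nu)$ on the closed convex hull of $y_j(P')$. For $x\in P'$ we have $d(x,w)\le9\Delta/8$. By Lemma \ref{lem:pyth} and the minimality of $y_j(x)$,
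\begin{equation}\label{eq:ball}
H(y_j(x)|w)\le H(y_j(x)|\nu)-H(w|\nu)\le t_jd(x,w)^2\le2t_j\Delta^2.
\end{equation}

Suppose that $z_1,\dots,z_M\in y_j(P')$ have mutual distances greater than $\Delta/8$. Take $k=\lceil(32\tau/\Delta)^2\rceil\le2^{11}\tau^2/\Delta^2$. The events $G_i=\{\|\widehat B_k-B(z_i)\|\le\Delta/16\}$ are disjoint, so $w^{\otimes k}(G_i)\le1/M$ for some $i$. On the other hand, $z_i^{\otimes k}(G_i)\ge1/2$ by Markov's inequality. The data processing inequality and \eqref{eq:ball} give
\[
\tfrac12\log M-\log2\le kH(z_i|w)\le2^{12}c_02^j.
\]
Thus $M\le4\cdot2^{2^{j-2}}<2^{2^j}$. If $z_1,\dots,z_M$ is a maximal such family, every point of $P'$ is within $\Delta/4$ of some $z_i$. This proves the claim.

Let $\mathcal P_0=\mathcal P_1=\mathcal P_2=\{K\}$. For $j\ge2$, obtain $\mathcal P_{j+1}$ by splitting each $P\in\mathcal P_j$ of positive diameter into $P\setminus P'$ and the pieces of $P'$. This sequence is admissible, and
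\[
\Delta(P_{j+1}(x))\le\tfrac12\Delta(P_j(x))+8r_j(x),\qquad j\ge2.
\]
So the numbers $a_j=2^{j/2}\Delta(P_j(x))$ satisfy $a_0,a_1,a_2\le2\tau$ and $a_{j+1}\le a_j/\sqrt2+12\cdot2^{j/2}r_j(x)$ for $j\ge2$. Iterating this and using \eqref{eq:r}, we get $\sum_ja_j^2\lesssim\tau^2\Theta$.
\end{proof}

By symmetrization and Lemma \ref{lem:mat}(i), the empirical mean $k^{-1}\sum_lB_{I_l}$ always satisfies the hypothesis with $\tau=C\sqrt{\log(em)}$. Hence
\begin{equation}\label{eq:hull}
\gamma_{2,2}(B(\Sigma_{N,s}))^2\lesssim\log(em)\log(3+2N/s).
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:hull}]
Replace each complex matrix $A$ by the real $2m\times n$ matrix obtained by stacking its real and imaginary parts. This map is real-linear. It preserves $\|A\xi\|_2$ and $\|A\|_F$, and it does not increase $\|A\|$. Use the $4N$ matrices $\pm B_i$, $\pm\sqrt{-1}B_i$, and split each coefficient into four nonnegative parts. Then $\A\subset2B(\Sigma_{4N,s})$. Since $\ell(m)^2\lesssim\log(em)$, the bounds \eqref{eq:Lambda} and \eqref{eq:hull} give
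\begin{equation}\label{eq:Whull}
W(\A)^2\lesssim\log(em)\log(eN/s).
\end{equation}
As $\Mop(\A)\le1$, Theorem \ref{thm:main} completes the proof.
\end{proof}

\subsection{R.I.P. of Partial Random Circulant Matrices}
Let $S$ be the cyclic shift, $(Sz)_i=z_{i-1}$, and let $R_\Omega$ be the restriction to $\Omega$. Put $B_j=R_\Omega S^j$ for $j\in\mathbb Z_n$, and $\A=B(\Sigma_{n,s})$. Then
\[
\Phi x=m^{-1/2}B(x)\eta,\qquad\E\|B(x)\eta\|_2^2=\|B(x)\|_F^2=m\|x\|_2^2.
\]
For this family we can improve \eqref{eq:hull}.

Call the sets $c+\Omega$ and $c-\Omega$, $c\in\mathbb Z_n$, \emph{windows}, and write $x(E)=\sum_{j\in E}x_j$. For an integer $q\ge1$, define
\begin{align*}
\mathcal H_q&=\{B(x):x\in\Sigma_{n,s}\text{ is supported in a union of $q$ windows}\},\\
\mathcal L_q&=\{B(x):x\in\Sigma_{n,s},\ x(E)\le1/q\text{ for every window }E\},
\end{align*}
where windows may be repeated. Given $x\in\Sigma_{n,s}$, keep deleting its entries on any window whose remaining mass exceeds $1/q$. This stops after fewer than $q$ steps. Moreover, the entries of $B(x)$ are $x_{i-c}$, so a matrix in $\mathcal L_q$ is nonnegative, with row sums at most $1$ and column sums $x(\Omega-c)\le1/q$. With Schur's test, we obtain
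\begin{equation}\label{eq:split}
\A\subset\mathcal H_q+\mathcal L_q,\qquad\Mop(\mathcal L_q)\le q^{-1/2}.
\end{equation}
From now on $Q=\lceil\log^2(em)\rceil$ and $1\le s\le m$.

\begin{mylem}\label{lem:light}
We have $\gamma_{2,2}(\mathcal L_Q)^2\lesssim\log(en)$.
\end{mylem}
\begin{proof}
The vectors defining $\mathcal L_Q$ form a compact convex set $K$. We verify the hypothesis of Proposition \ref{pro:gamma} with a universal $\tau$. For $k\le Q$, the choice $\widehat B_k=0$ works by \eqref{eq:split}. For $k>Q$ we use the empirical mean. Let $I_1,\dots,I_k$ be independent with law $y\in K$, and put $Z_l=\varepsilon_lB_{I_l}$ and $X=\sum_lZ_l$. By symmetrization, it suffices to prove $\E\|X\|\lesssim\sqrt k$.

The diagonal part $\sum_lZ_lZ_l^\top$ of $XX^\top$ has norm at most $k$. The remainder is four times the average of $\sum_{l\in F,\,l'\notin F}Z_lZ_{l'}^\top$ over all $F\subset\{1,\dots,k\}$. For fixed $F$ we may replace $Z_{l'}$ by $\tilde Z_{l'}$, and then restore the missing centered terms by Jensen's inequality. Thus
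\begin{equation}\label{eq:XX}
\E\|X\|^2\le k+4\E\|X\tilde X^\top\|.
\end{equation}

Condition on $X$. Then $X\tilde X^\top=\sum_l\tilde\varepsilon_lXB_{\tilde I_l}^\top$ is a sum of independent centered $m\times m$ matrices of norm at most $\|X\|$. We estimate its two variances. The matrix $\sum_jy_jB_j^\top B_j$ is diagonal, with entries $y(\Omega-c)\le1/Q$. Therefore
\[
\Big\|\sum_jy_jXB_j^\top B_jX^\top\Big\|\le\|X\|^2/Q.
\]
For the other variance, write $X=R_\Omega M$ with $M$ circulant. Let $z\in\mathbb R^m$ be a unit vector and $v=MR_\Omega^\top z$. Since $M$ is normal, $\|v\|_2=\|X^\top z\|_2\le\|X\|$. Since $M$ commutes with $S$,
\[
\sum_jy_j\|XB_j^\top z\|_2^2=\sum_jy_j\|R_\Omega S^{-j}v\|_2^2=\sum_cv_c^2\,y(c-\Omega)\le\|X\|^2/Q.
\]
By Lemma \ref{lem:mat}(ii) and $k>Q$,
\[
\E_{\tilde X}\|X\tilde X^\top\|\lesssim\|X\|\big(\sqrt{k\log(em)/Q}+\log(em)\big)\lesssim\sqrt k\,\|X\|.
\]
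Now \eqref{eq:XX} gives $\E\|X\|^2\lesssim k+\sqrt k\,\E\|X\|$, and so $\E\|X\|\lesssim\sqrt k$.
\end{proof}

\begin{mylem}\label{lem:heavy}
Let $\rho^2=\log(em)\log(3+2Qm/s)$. Then
\[
\gamma_{2,2}(\mathcal H_Q)^2\lesssim\ell(m)\big(\log(en)+\rho^2\big).
\]
\end{mylem}
\begin{proof}
Put $u=\log_2(2n)$. For $q\le Q$, the family $\mathcal H_q$ is a union of at most $2^{qu}$ subfamilies, one for each choice of windows. Each involves at most $Qm$ of the $B_j$, so by \eqref{eq:hull} it has an admissible sequence with $\sup_A\sum_j2^j\Delta(P_j(A))^2\lesssim\rho^2$. Fix these sequences, and assign each element of $\mathcal H_q$ to one subfamily containing it. When $qu\le2^j$, the choice of a subfamily and of a cell at level $j$ partitions $\mathcal H_q$ into at most $2^{2^{j+1}}$ sets. Call this partition $\mathcal R_{q,j}$.

We apply \eqref{eq:nonnested} to $\mathcal H_Q$, choosing $\mathcal Q_j$ in three ranges.

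If $2^j<u$, we take the trivial partition. These levels contribute $O(u)$ in total.

If $u\le2^j<Qu$, let $q=\lfloor2^j/u\rfloor$. Decompose each element of $\mathcal H_Q\subset\A$ as in \eqref{eq:split}, and classify it by the cell of $\mathcal R_{q,j}$ containing its first summand. The classes have diameter at most
\[
C2^{-j/2}\rho+2q^{-1/2}\lesssim2^{-j/2}(\rho+\sqrt u).
\]
There are at most $1+\log_2Q\lesssim\ell(m)$ such levels, and each contributes $O(\rho^2+u)$.

If $2^j\ge Qu$, we take $\mathcal Q_j=\mathcal R_{Q,j}$. These levels contribute $O(\rho^2)$ in total.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:circ}]
Either hypothesis implies $s\le m$. Let $f(x)=\|\Phi x\|_2^2-\|x\|_2^2$. If $x$ is a nonnegative $s$-sparse unit vector, then $x/\sqrt s\in\Sigma_{n,s}$, so $|f(x)|\le(s/m)Z_\A(\eta)$. For general real $x$, the parallelogram identity gives $f(x)=2f(x^+)+2f(x^-)-f(x^++x^-)$. Hence
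\begin{equation}\label{eq:red}
\delta_s\le\frac{3s}mZ_\A(\eta),\qquad M_F(\A)\le\sqrt{m/s},\qquad\Mop(\A)\le1.
\end{equation}

Let $w=\log^{1/\alpha-1/2}(en)(1+W(\A))$. By \eqref{eq:main},
\[
\|\delta_s\|_{L_p}\lesssim_{\alpha,L}\theta_p+\theta_p^2,\qquad\theta_p=\sqrt{s/m}\,(w+p^{1/\alpha}).
\]
Suppose that
\begin{equation}\label{eq:goal}
w^2\le c\,\delta^2m/s
\end{equation}
for a sufficiently small $c=c(\alpha,L)$. Then $p=(c\delta^2m/s)^{\alpha/2}$ is at least $1$, and $\theta_p\le2\sqrt c\,\delta$, so $\|\delta_s\|_{L_p}\le\delta/e$. Markov's inequality then gives \eqref{eq:prob}. It remains to check \eqref{eq:goal}.

Under \eqref{eq:c2}, it follows from \eqref{eq:Whull}. Now assume \eqref{eq:c1}, and write $\ell=\ell(m)$ and $t=m/s$. Combining \eqref{eq:subadd}, \eqref{eq:split}, Lemmas \ref{lem:light} and \ref{lem:heavy}, and \eqref{eq:Lambda}, and using $m\le n$, we get
\[
1+W(\A)^2\lesssim\ell^2\log(en)+\ell\log(em)\log t.
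\]
The hypothesis says that
\[
t\ge t_0:=C_1\delta^{-2}\log^{2/\alpha}(en)\,\ell\,\big(\ell+\log(1/\delta)\big),
\]
where we may take $C_1\ge e$. Then $(\log t)/t\le(\log t_0)/t_0$, and $\log t_0\lesssim_\alpha\log C_1+\log(1/\delta)+\ell(n)$. The function $\log(ez)/z$ decreases on $[1,\infty)$, so $\log(em)\ell(n)\le\log(en)\ell(m)$. It follows that
\[
\log(em)\log t_0\lesssim_\alpha(\log C_1)\log(en)\big(\ell+\log(1/\delta)\big).
\]
Therefore $w^2/t\lesssim_\alpha\delta^2(\log C_1)/C_1$, which gives \eqref{eq:goal} for large $C_1$.
\end{proof}

\subsection{R.I.P. of Time-Frequency Structured Random Matrices}
\begin{proof}[Proof of Theorem \ref{thm:gabor}]
The $m^2$ matrices $\pi(a,\chi)$ are unitary and mutually orthogonal in the Frobenius inner product. For $V_x=\sum_{a,\chi}x_{a,\chi}\pi(a,\chi)$ we therefore have
\[
\Psi_hx=m^{-1/2}V_x\eta,\qquad\E\|V_x\eta\|_2^2=\|V_x\|_F^2=m\|x\|_2^2.
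\]
The family $\A=\{V_x/\sqrt s:x\text{ is $s$-sparse},\ \|x\|_2\le1\}$ satisfies \eqref{eq:red}. It also satisfies the assumptions of Corollary \ref{cor:hull} with $n=m$ and $N=m^2$. So the argument following \eqref{eq:red} applies with $w^2=\log^{1+2/\alpha}(em)$, and \eqref{eq:goal} is exactly our hypothesis.
\end{proof}

\section{Discussions}

(1) For a finite family, $\Lambda(\A)\lesssim\gamma_2(\A)$, and hence $W(\A)\lesssim\ell(m)\Gamma$ with $\Gamma$ as in \eqref{eq:KMR}. To see this, take $\gamma>\gamma_2(\A)$ and a corresponding admissible sequence whose cells are eventually singletons. Choose a point in each cell, and write $A=A_0+\sum_{j\ge0}C_j$, where $C_j$ is the difference of the points chosen in $P_{j+1}(A)$ and $P_j(A)$. Then $\sum_j2^{j/2}\|C_j\|\le\gamma$.

To each cell of $\mathcal P_{j+1}$ with $C_j\ne0$, attach the matrix $2\gamma2^{-j/2}C_j/\|C_j\|$ and the weight $\nu=2^{-2^{j+2}}$. Its coefficient is $2^{j/2}\|C_j\|/(2\gamma)$ if $A$ lies in that cell, and $0$ otherwise. Add the matrix $2A_0$, with weight and coefficient $1/2$. Since $\varphi(x,\nu)\le x\log(1/\nu)+\nu$ for $x\le1$, and $\varphi(1/2,1/2)=0$, we get \eqref{eq:rep} with $\lambda\lesssim\gamma$.

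(2) The diagonal case also has a consequence. Let $a_1,\dots,a_m\in\mathbb C^N$ be independent, with $\|a_i\|_\infty\le1$ and $\E|\langle x,a_i\rangle|^2=\|x\|_2^2$ for all $x$. Let $\delta_s$ be the restricted isometry constant of $x\mapsto m^{-1/2}(\langle x,a_i\rangle)_{i\le m}$. Symmetrization and Jensen's inequality give
\[
\E\delta_s\lesssim\frac1m\E\sup_x\Big|\sum_ig_i\tilde g_i|\langle x,a_i\rangle|^2\Big|,
\]
where $x$ runs over $s$-sparse unit vectors. Condition on the $a_i$. The matrices $s^{-1/2}\operatorname{diag}(\langle x,a_i\rangle)$ satisfy \eqref{eq:Whull} and $M_F^2\le(1+\delta_s)m/s$. Proposition \ref{pro:gauss} yields $\E\delta_s\lesssim\theta\sqrt{1+\E\delta_s}+\theta^2$, where $\theta^2=(s/m)\log(em)\log(eN/s)$. Thus, for $0<\delta<1$, we have $\E\delta_s\le\delta$ as soon as
\[
m\ge C\delta^{-2}s\log(em)\log(eN/s).
\]
For flat orthogonal transforms, \cite{BIK} proves a high-probability statement under the condition $m\gtrsim\delta^{-5}s\log(2s/\delta)\log(2eN/s)$, and remarks that $\delta^{-5}$ can be lowered to $\delta^{-2}\log(2/\delta)$.

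(3) Two gaps remain. We do not know whether one of the two iterated logarithms in \eqref{eq:c1} can be removed. For Theorem \ref{thm:gabor} we prove optimality only when $\alpha=2$ and $G=\mathbb Z_2^d$, and fewer rows may suffice for cyclic groups.

\section{Appendix}
\subsection{Lower Bounds}
We call $\eta$ a Weibull vector if its entries are i.i.d. and symmetric with $\Pp\{|\eta_i|>c_\alpha t\}=e^{-t^\alpha}$, where $c_\alpha$ makes the variance $1$. The obstruction in (ii) below is the one known for matrices with independent entries \cite{ALPT}. The pigeonhole argument in (iii) adapts Bourgain's example for sets of characters (see \cite{GMPT}).

\begin{mypro}\label{pro:lower}
(i) For large $m$, with $n=m$, $N=m^3$ and $s=1$, there is a family $\A$ as in Corollary \ref{cor:hull} such that, for a Weibull vector and $p=1$, both sides of \eqref{eq:main} are of order $\log^{1+2/\alpha}m$.

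The following bounds hold with probability tending to $1$ as the length of $\eta$ tends to infinity.

(ii) For a Weibull vector, any $\Omega$ and $s\le n/4$, the matrix $\Phi$ has $1+\delta_s\gtrsim_\alpha(s/m)\log^{2/\alpha}(n/s)$.

(iii) For a standard Gaussian vector, $\Omega=\mathbb Z_n$ and $s\le n/6$, the matrix $\Phi$ has $1+\delta_s\gtrsim(s/n)\log n\log(n/s)$.

(iv) For a standard Gaussian vector, $G=\mathbb Z_2^d$ and $s\le m$, the matrix $\Psi_h$ has $1+\delta_s\gtrsim(s/m)\log^2m$.
\end{mypro}
\begin{proof}
We use the following fact three times. Let $1\le k\le n/4$. Among $n$ independent standard exponential variables, the number exceeding $\frac12\log(n/k)$ is binomial with mean $\sqrt{nk}\ge2k$. By Chebyshev's inequality, it is at least $k$ with probability at least $1-4/\sqrt n$.

(i) Let $k=\lfloor\log_2m\rfloor$, and let $B_1,\dots,B_N$ be diagonal matrices with independent random signs on the diagonal. For a $k$-element set $I\subset\{1,\dots,m\}$, let $A_I$ be the average of those $B_j$ whose entries on $I$ all equal $1$. There are at least $m^2/2$ such $B_j$, except with probability $e^{-m^2/8}$. Given this, each diagonal entry of $A_I$ outside $I$ has modulus at most $m^{-1/2}$, except with probability $2e^{-m/4}$. By a union bound, for large $m$ we can fix the signs so that $\|A_I\|_F^2\le k+1$ for all $I$.

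Let $\A$ consist of these $A_I$. Since $\|A_I\eta\|_2^2\ge\sum_{i\in I}\eta_i^2$, the fact above gives
\[
\E Z_\A(\eta)\ge c(\alpha)k\log^{2/\alpha}m-(k+1)\gtrsim_\alpha\log^{1+2/\alpha}m.
\]
The upper bound of Corollary \ref{cor:hull} has the same order.

(ii) Each row of $\sqrt m\,\Phi$ is a permutation of $\eta$. Hence $m(1+\delta_s)$ is at least the sum of the $s$ largest $\eta_i^2$, and we apply the fact with $k=s$.

(iii) Put $\hat x(\omega)=\sum_jx_je^{-2\pi\sqrt{-1}\,j\omega/n}$ and $k=\lfloor\log_6(n/s)\rfloor$. The variables $|\hat\eta(\omega)|^2/n$, $0<\omega<n/2$, are independent standard exponentials. With probability tending to $1$, they exceed $\frac14\log n$ at some $k$ frequencies $\omega_1,\dots,\omega_k$. Divide the unit circle into six equal arcs. Since $n6^{-k}\ge s$, there is a set of $s$ residues $j$ on which, for each $l$, the numbers $e^{-2\pi\sqrt{-1}\,j\omega_l/n}$ lie in a single arc. Its normalized indicator $x$ has $|\hat x(\omega_l)|^2\ge3s/4$ for all $l$. Therefore
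\[
\|\Phi x\|_2^2=n^{-2}\sum_\omega|\hat\eta(\omega)|^2|\hat x(\omega)|^2\ge\frac{3ks\log n}{16n}.
\]

(iv) Consider the $2^{d(d-1)/2}$ unit vectors $f_q=m^{-1/2}((-1)^{q(t)})_{t\in G}$, where $q(t)=\sum_{i<j}q_{ij}t_it_j$ with $q_{ij}\in\mathbb Z_2$. A nonzero form of this kind is nonzero on at least a quarter of $G$, so these vectors are $1$-separated. By Sudakov's inequality and Gaussian concentration, with probability tending to $1$ some $q$ has $\langle f_q,\eta\rangle\gtrsim d$.

For each $a\in G$, the function $q(t+a)-q(t)$ is affine in $t$. So there is a character $\chi_a$ with $\pi(a,\chi_a)f_q=\pm f_q$. The matrix $\pi(a,\chi_a)$ is real orthogonal, so its transpose acts on $f_q$ by the same sign. Choose $s$ values of $a$, and give $x$ the entries $\pm s^{-1/2}$ at $(a,\chi_a)$, with these signs. Then
\[
\|\Psi_hx\|_2\ge\langle f_q,\Psi_hx\rangle=\sqrt{s/m}\,\langle f_q,\eta\rangle\gtrsim\sqrt{s/m}\,\log m.\qedhere
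\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALM} R. Adamczak, R. Lata{\l}a and R. Meller, Hanson--Wright inequality in Banach spaces, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56 (2020), 2356--2376.

\bibitem{ALPT} R. Adamczak, A. E. Litvak, A. Pajor and N. Tomczak-Jaegermann, Restricted isometry property of matrices with independent columns and neighborly polytopes by random sampling, \emph{Constr. Approx.} 34 (2011), 61--88.

\bibitem{AG} M. A. Arcones and E. Gin\'e, On decoupling, series expansions, and tail behavior of chaos processes, \emph{J. Theoret. Probab.} 6 (1993), 101--122.

\bibitem{BMM} W. Bednorz, R. Martynek and R. Meller, A Gaussian chain rule proof of the Banach space Hanson--Wright bound, arXiv:2609.23147.

\bibitem{BV} F. Bolley and C. Villani, Weighted Csisz\'ar--Kullback--Pinsker inequalities and applications to transportation inequalities, \emph{Ann. Fac. Sci. Toulouse Math.} 14 (2005), 331--352.

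\bibitem{BIK} W. Burstein, A. Iosevich and B. Krause, Fourier ratio and restricted isometry via entropic descent, arXiv:2609.22568.

\bibitem{CT} E. J. Cand\`es and T. Tao, Decoding by linear programming, \emph{IEEE Trans. Inform. Theory} 51 (2005), 4203--4215.

\bibitem{Cs} I. Csisz\'ar, $I$-divergence geometry of probability distributions and minimization problems, \emph{Ann. Probab.} 3 (1975), 146--158.

\bibitem{DS} G. Dai and Z. Su, Uniform Hanson--Wright type deviation inequalities for $\alpha$-subexponential random vectors, arXiv:2405.07207.

\bibitem{DSUW} G. Dai, Z. Su, V. Ulyanov and H. Wang, On log-concave-tailed chaoses and the restricted isometry property, arXiv:2401.14860.

\bibitem{GMPT} O. Gu\'edon, S. Mendelson, A. Pajor and N. Tomczak-Jaegermann, Majorizing measures and proportional subsets of bounded orthonormal systems, \emph{Rev. Mat. Iberoam.} 24 (2008), 1075--1095.

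\bibitem{HPX} M. Huang, Y. Pang and Z. Xu, Improved bounds for the RIP of subsampled circulant matrices, arXiv:1808.07333.

\bibitem{KMR} F. Krahmer, S. Mendelson and H. Rauhut, Suprema of chaos processes and the restricted isometry property, \emph{Comm. Pure Appl. Math.} 67 (2014), 1877--1904.

\bibitem{LS} R. Lata{\l}a and M. Strzelecka, Comparison of weak and strong moments for vectors with independent coordinates, \emph{Mathematika} 64 (2018), 211--229.

\bibitem{LT} M. Ledoux and M. Talagrand, \emph{Probability in Banach Spaces}, Springer, 1991.

\bibitem{LP} F. Lust-Piquard, In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 303 (1986), 289--292.

\bibitem{MRW} S. Mendelson, H. Rauhut and R. Ward, Improved bounds for sparse recovery from subsampled random convolutions, \emph{Ann. Appl. Probab.} 28 (2018), 3491--3527.

\bibitem{RRT} H. Rauhut, J. Romberg and J. A. Tropp, Restricted isometries for partial random circulant matrices, \emph{Appl. Comput. Harmon. Anal.} 32 (2012), 242--254.

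\bibitem{Tal} M. Talagrand, \emph{Upper and Lower Bounds for Stochastic Processes}, 2nd ed., Springer, 2021.

\bibitem{Tropp} J. A. Tropp, An introduction to matrix concentration inequalities, \emph{Found. Trends Mach. Learn.} 8 (2015), 1--230.

\bibitem{vH} R. van Handel, Chaining, interpolation and convexity II: the contraction principle, \emph{Ann. Probab.} 46 (2018), 1764--1805.

\bibitem{Zhao} G. Zhao, Fixed splits for Banach-valued chaoses, arXiv:2612.04243.

\end{thebibliography}

\end{document}
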